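\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}

\title[Waist of a convex polytope]{Waist of a convex polytope and
  topological overlap of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thmN}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ov}{ov}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\begin{abstract}
  We prove a waist inequality for an arbitrary convex polytope. Every
  continuous map from the polytope to $\R^k$ has a fibre meeting
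  $k$-faces of total external angle at least $1$, up to an explicit
  term coming from the faces of smaller dimension. The constant $1$ is
  optimal for every $k$. As an application, every continuous map from
  the $n$-cube to $\R^k$ has a fibre meeting at least
  $2^{n-k}-O_k(n^{k-1})$ faces of dimension $k$. So the topological
  overlap constant of the cube decays exponentially with $k$, whereas
  the filling method only gives a factorial bound. A second
  application concerns the permutohedron.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Presentation of the results}

The \textit{topological overlap} $\ov_k(P)$ of a polytope $P$ is the
largest integer $N$ such that, for every continuous map
$f:P\rightarrow \R^k$, some point of $\R^k$ lies in the images of $N$
faces of dimension $k$. For affine maps of a simplex, the problem of
estimating it goes back to Boros and F\"uredi \cite{BF} and to
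B\'ar\'any \cite{Bar}. Gromov \cite{Gro10} treated all continuous maps
by a method based on filling inequalities for cochains modulo $2$. This
method was simplified in \cite{Kar}, refined in \cite{MW} and
\cite{KMS}, and written for general cell complexes in \cite{DKW}. It
fills $k$ times in succession and adds up the fillings over the boundary
of a simplex at each step. So it loses a factor of the order of
$(k+1)!$. The upper bounds obtained from explicit maps decay only
exponentially with $k$ (see \cite{BMN} for the simplex). Whether the
factorial is an artefact of the method is the basic quantitative
question about it.

This paper answers the question for the cube $I^n=[0,1]^n$. The filling
constants of the cube are equal to $1$ \cite{Gro10} \cite{DK}, and the
filling method gives a lower bound of the order of $2^n/(k+1)!$ for
$\ov_k(I^n)$. We know of no earlier lower bound whose constant decays
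only exponentially. Sharp inequalities are known when the fibres are
measured by volume: they are due to Gromov \cite{Gro03} for the Gaussian
measure and to Klartag \cite{Kla} for the cube. They do not count faces,
since a fibre may have a large volume and meet very few $k$-faces.

Our approach works for every polytope, provided that each face $F$ is
counted with its external angle $\gamma(F)$, i.e. with the solid angle
of its normal cone. Our main theorem is

\begin{thmN} (Theorem~\ref{main} and Proposition~\ref{sharp}) Let $P$ be
  a convex polytope, let $k\geq 1$ and let $f:P\rightarrow \R^k$ be a
  continuous map. There exists $y\in\R^k$ such that
  \[
  \sum_{\substack{y\in f(F)\\ \dim F=k}}\gamma(F)\;+\;
  k\sum_{\substack{y\in f(F)\\ \dim F<k}}2^{k-\dim F}\gamma(F)\;\geq\;1.
  \]
  The right-hand side cannot be increased, even if the second sum is
  multiplied by an arbitrary constant depending on $k$.
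\end{thmN}

The second sum is an error term. Indeed, a fibre of a map in general
position meets few faces of dimension less than $k$. The first
application is:

\begin{thmN} (Theorem~\ref{cube} and Proposition~\ref{upper}) For all
  $1\leq k\leq n$, one has
  \[
  \ov_k(I^n)\geq 2^{n-k}-k^2\sum_{j<k}\binom{n}{j}
  \qquad\hbox{and}\qquad
  \ov_k(I^n)\geq \frac{2^{n-k}}{k^3+1}.
  \]
  For every fixed $k\geq 1$, one has
  \[
  \Big(\frac12\Big)^k\leq \liminf_{n\to\infty}\frac{\ov_k(I^n)}{2^n}
  \leq\limsup_{n\to\infty}\frac{\ov_k(I^n)}{2^n}\leq\Big(\frac23\Big)^k.
  \]
\end{thmN}

So the overlap constant of the cube is exponential in $k$. We do not
determine its exact value. For $k=1$ it is $2/3$, by the
edge-isoperimetric theorem of Harper \cite{Har}. Nor do we remove the
polynomial term from the first inequality. The second application is:

\begin{thmN} (Theorem~\ref{perm}) Let $\Pi_n$ be the permutohedron with
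  $n!$ vertices. For every fixed $k\geq 1$, one has
  $\ov_k(\Pi_n)\geq (2^{-k/2}-o(1))\,(n-k)!$ as $n\to\infty$.
\end{thmN}

The proof applies Gromov's Gaussian waist theorem to the normal fan. The
idea of studying the graph of a polytope through an isoperimetric
inequality on its normal fan, which corresponds to $k=1$, is used for
diameter bounds in \cite{BDEHN}. In higher codimension, the obstacle is
that a fibre passing through a face of dimension less than $k$ spreads
over a cone of too large a dimension. We first multiply $P$ by a large
cube, which makes the measure of these cones exponentially small. We
then show that the total cost of this multiplication is a convergent
series.

\subsection{Outline of the paper}

Section~\ref{faces} contains two facts about small perturbations of a
map. Section~\ref{product} uses them to extend a map from $P$ to
$P\times I^m$ while controlling its fibres uniformly in $m$.
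Section~\ref{waist} proves the main theorem and its optimality. The two
applications are in Section~\ref{applications}.

\subsection{Prerequisites and notations}

Only elementary facts about convex polytopes and their normal fans are
needed \cite{Zie}, together with Theorem~\ref{gromov} below. The integer
$k\geq 1$ is fixed throughout. A polytope is always supposed to have a
non-empty interior in its ambient Euclidean space. Its faces are
non-empty and closed, and the polytope is one of them. The segment
$[0,1]$ is denoted by $I$. The closed unit ball of $\R^D$ is denoted by
$B^D$, and the standard Gaussian probability measure of $\R^D$ by
$\mu_D$. One has $\mu_D(tB^D)\leq t^D$ for all $t\geq 0$, and
$\mu_D(tB^D)/t^D$ has a positive limit as $t\to 0$. The distance between
two maps is the uniform distance.

\section{About the faces met by a fibre}
\label{faces}

\subsection{External angle}

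Let $F$ be a face of a polytope $P\subset\R^d$. The \textit{normal cone}
$N_F$ is the set of $u\in\R^d$ such that the maximum of
$\langle u,-\rangle$ on $P$ is attained at every point of $F$. It is a
polyhedral cone which spans the orthogonal complement of the direction
of $F$. If $G\subset F$, then $N_F\subset N_G$. The \textit{external
  angle} $\gamma(F)>0$ is the standard Gaussian measure of $N_F$ inside
its linear span. In particular $\gamma(P)=1$.

The faces of a product of polytopes are the products of faces, and
$N_{F\times C}=N_F\times N_C$. So $\gamma(F\times C)=\gamma(F)\gamma(C)$.
A face of dimension $i$ of $I^m$ has the external angle $2^{i-m}$.

\begin{nota} Let $f:P\rightarrow\R^k$ be a continuous map and let
  $y\in\R^k$. The set of faces $F$ of $P$ such that $y\in f(F)$ is
  denoted by $\F(f,y)$. For $j\geq 0$, let
  \[\boxed{w_j(f,y)=\sum_{F\in\F(f,y),\ \dim F=j}\gamma(F)}.\]
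\end{nota}

\subsection{Perturbing a map}

\begin{lem} \label{stable} Let $f:P\rightarrow\R^k$ be a continuous map
  and let $\eta>0$. There exists $\rho>0$ with the following property.
  For every $y\in\R^k$, there exists $y'\in\R^k$ with $|y-y'|\leq\eta$
  such that every face $F$ with $\dist(y,f(F))\leq\rho$ belongs to
  $\F(f,y')$.
\end{lem}

\begin{proof} Let $\A$ be a non-empty set of faces. Let
  $Z_\A=\bigcap_{F\in\A}f(F)$, and let $Y_\A$ be the closed set of
  points at distance at least $\eta$ from $Z_\A$. It is the whole of
  $\R^k$ if $Z_\A$ is empty. The function
  $y\mapsto\max_{F\in\A}\dist(y,f(F))$ is continuous, tends to infinity
  at infinity, and does not vanish on $Y_\A$. So it has a positive
  minimum $\rho_\A$ on $Y_\A$. Choose $\rho>0$ smaller than all the
  $\rho_\A$.

  Given $y$, let $\A$ be the set of faces $F$ with
  $\dist(y,f(F))\leq\rho$. If $\A$ is empty, take $y'=y$. Otherwise
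  $y\notin Y_\A$, and one takes for $y'$ a point of $Z_\A$ closest to
  $y$.
\end{proof}

\subsection{Thin map}

\begin{defn} A continuous map $g:P\rightarrow\R^k$ is {\rm thin} if, for
  every $y\in\R^k$, the set $\F(g,y)$ ordered by inclusion has at most
  $k$ minimal elements of dimension less than $k$.
\end{defn}

\begin{prop} \label{thin} Every continuous map $f:P\rightarrow\R^k$ is a
  uniform limit of thin maps.
\end{prop}

\begin{proof} Take a triangulation of $P$ in which every face is a
  subcomplex, and let $T$ be its barycentric subdivision. If an open
  simplex of $T$ lies in the relative interior of a face $G$, then one
  of its vertices lies in the relative interior of $G$. Let $V$ be the
  vertex set of $T$. For $p\in(\R^k)^V$, let $g_p$ be the map which is
  affine on each simplex and equal to $p$ on $V$. If $T$ is fine and if
  $p$ is close to the restriction of $f$ to $V$, then $g_p$ is close to
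  $f$. It therefore suffices to prove that $g_p$ is thin for almost
  every $p$.

  Suppose that $\F(g_p,y)$ has $k+1$ distinct minimal elements
  $G_0,\dots,G_k$ of dimension at most $k-1$. By minimality,
  $y=g_p(x_i)$ for some $x_i$ in the relative interior of $G_i$. Let
  $\sigma_i$ be the open simplex containing $x_i$, and let $v_i$ be a
  vertex of $\sigma_i$ in the relative interior of $G_i$. For $l\neq i$,
  one has $G_i\not\subset G_l$. So $v_i\notin G_l$, and $v_i$ is not a
  vertex of $\sigma_l$.

  Fix the simplices $\sigma_i$ and the vertices $v_i$; there are
  finitely many choices. The equations $g_p(x_i)=g_p(x_0)$ for
  $1\leq i\leq k$ express $p(v_1),\dots,p(v_k)$ as smooth functions of
  $(x_0,\dots,x_k)\in\sigma_0\times\dots\times\sigma_k$ and of the other
  values of $p$. So $p$ lies in the image by a smooth map of a manifold
  of dimension at most
  \[(k+1)(k-1)+k(|V|-k)=k|V|-1.\]
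  This image has measure zero in $(\R^k)^V$.
\end{proof}

\section{Multiplying a polytope by a cube}
\label{product}

\subsection{The faces of small dimension}

\begin{lem} \label{low} Let $g:P\times I^m\rightarrow\R^k$ be a thin
  map, let $y\in\R^k$ and let $j<k$. Let $\A$ be a set of faces of $P$
  which contains $F$ whenever $F\times C\in\F(g,y)$ for some face $C$ of
  $I^m$. Then
  \[
  w_j(g,y)\leq k\sum_{F\in\A,\ \dim F\leq j}
  2^{\,j-\dim F-m}\binom{m}{j-\dim F}\gamma(F).
  \]
\end{lem}

\begin{proof} Let $F_1\times C_1,\dots,F_r\times C_r$ be the minimal
  elements of $\F(g,y)$ of dimension less than $k$. One has $r\leq k$.
  Fix $F\in\A$ with $\dim F\leq j$, and let $i=j-\dim F$. If
  $F\times C\in\F(g,y)$ and $\dim C=i$, then $C$ contains one of the
  $C_l$. A face of $I^m$ is contained in at most $\binom{m}{i}$ faces of
  dimension $i$. So there are at most $k\binom{m}{i}$ possibilities for
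  $C$, and for each of them $\gamma(F\times C)=2^{i-m}\gamma(F)$.
\end{proof}

\subsection{Extending a map to the product}

Fix a continuous map $f:P\rightarrow\R^k$. For $r>0$ and $y\in\R^k$, let
$W_j^r(y)$ be the sum of the external angles of the $j$-faces $F$ of $P$
such that $\dist(y,f(F))\leq r$. For $m\geq 0$ and $0\leq j<k$, let
\[
a_{m,j}=k\,2^{k-1-j}\sum_{l=0}^{m-1}2^{-l}\binom{l}{k-1-j}.
\]
Since $\sum_{l\geq 0}2^{-l}\binom{l}{i}=2$ for every $i\geq 0$, one has
\begin{equation}\label{series}
  a_{m,j}\leq k\,2^{k-j}\qquad\hbox{for all }m\geq 0.
\end{equation}

\begin{prop} \label{extend} For every $m\geq 0$ and every $r>0$, there
  exists a thin map $g:P\times I^m\rightarrow\R^k$ such that:
  \begin{enumerate}
  \item $|g(x,s)-f(x)|\leq r$ for all $(x,s)\in P\times I^m$;
  \item $w_k(g,y)\leq W_k^r(y)+\sum_{j<k}a_{m,j}W_j^r(y)$ for all
    $y\in\R^k$.
  \end{enumerate}
\end{prop}

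\begin{proof} We argue by induction on $m$, for all $r$ at once. For
  $m=0$, any thin map at distance at most $r$ from $f$ is suitable, and
  there is one by Proposition~\ref{thin}.

  Suppose the statement proved for $m$, and let $r>0$. Let
  $g:P\times I^m\rightarrow\R^k$ be the map obtained for $m$ and $r/2$.
  Apply Lemma~\ref{stable} to $g$ with $\eta=r/2$. It gives a number
  $\rho$, which can be supposed at most $r/2$. By
  Proposition~\ref{thin}, there is a thin map
  $g':P\times I^m\times I\rightarrow\R^k$ at distance at most $\rho$
  from $(x,s,t)\mapsto g(x,s)$. It satisfies the first condition.

  Let $y\in\R^k$, and let $y'$ be the point given by Lemma~\ref{stable}.
  Let $H$ be a face of $P\times I^m$ and $E$ a face of $I$. If
  $H\times E\in\F(g',y)$, then $\dist(y,g(H))\leq\rho$, and so
  $H\in\F(g,y')$. A $k$-face of $P\times I^m\times I$ is of one of two
  kinds. It is $H\times\{0\}$ or $H\times\{1\}$ with $\dim H=k$, and its
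  external angle is $\gamma(H)/2$. Or it is $H\times I$ with
  $\dim H=k-1$, and its external angle is $\gamma(H)$. Therefore
  \begin{equation}\label{step}
    w_k(g',y)\leq w_k(g,y')+w_{k-1}(g,y').
  \end{equation}
  Since $|y-y'|\leq r/2$, one has $W_j^{r/2}(y')\leq W_j^r(y)$ for all
  $j$. So the induction hypothesis gives
  \[w_k(g,y')\leq W_k^r(y)+\sum_{j<k}a_{m,j}W_j^r(y).\]
  If $F\times C\in\F(g,y')$, then $\dist(y',f(F))\leq r/2$, and so
  $\dist(y,f(F))\leq r$. Since $g$ is thin, Lemma~\ref{low} gives
  \[
  w_{k-1}(g,y')\leq k\sum_{j<k}2^{k-1-j-m}\binom{m}{k-1-j}W_j^r(y)
  =\sum_{j<k}(a_{m+1,j}-a_{m,j})W_j^r(y).
  \]
  Substituting these two estimates in (\ref{step}), one obtains the
  second condition for $m+1$.
\end{proof}

\section{The waist of a convex polytope}
\label{waist}

\subsection{The product with a large cube}

We use the Gaussian waist theorem in the following form.

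\begin{thm} (Gromov \cite{Gro03}; see also \cite{Kla}) \label{gromov}
  Let $D\geq k$ and let $\Phi:\R^D\rightarrow\R^k$ be a continuous map.
  There exists $y\in\R^k$ such that, for all $\eps>0$,
  \[\mu_D\big(\Phi^{-1}(y)+\eps B^D\big)\geq\mu_k(\eps B^k).\]
\end{thm}

\begin{prop} \label{large} Let $P\subset\R^d$ be a polytope and let
  $\eta>0$. If $m$ is large enough, then for every thin map
  $g:P\times I^m\rightarrow\R^k$, there exists $y\in\R^k$ with
  $w_k(g,y)\geq 1-\eta$.
\end{prop}

\begin{proof} In this proof, the letter $A$ denotes positive constants
  which depend only on $P$ and $k$. Let $m\geq k$, and put
  \[Q=P\times I^m,\qquad D=d+m,\qquad \eps=m^{-k-2},\qquad t=\eps+\eps^2.\]
  Let $\pi:\R^D\rightarrow Q$ be the nearest point projection. Choose
  $R>0$ such that $Q\subset R\eps^2B^D$. Apply Theorem~\ref{gromov} to
  the continuous map $\Phi(u)=g(\pi(Ru))$, and let $y$ be the resulting
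  point.

  Let $u\in\Phi^{-1}(y)$. Let $H$ be the face of $Q$ containing
  $\pi(Ru)$ in its relative interior. Then $H\in\F(g,y)$ and
  $Ru-\pi(Ru)\in N_H$. So $\dist(u,N_H)\leq\eps^2$. One obtains
  \begin{equation}\label{cover}
    \mu_k(\eps B^k)\leq
    \mu_D\Big(\bigcup_{H\in\F(g,y)}\big(N_H+tB^D\big)\Big).
  \end{equation}
  We estimate separately the contributions of the faces of dimension
  greater than $k$ and of dimension at most $k$.

  If $\dim H>k$, then $N_H\subset N_{H'}$ for any $(k+1)$-face $H'$ of
  $H$. The linear span of $N_{H'}$ has codimension $k+1$. Writing
  $H'=F\times C$, this span depends only on $F$ and on the set of
  coordinate directions of $C$, which has at most $k+1$ elements. So
  there are at most $A(m+1)^{k+1}$ such subspaces. The $t$-neighbourhood
  of each of them has measure $\mu_{k+1}(tB^{k+1})\leq t^{k+1}$. The
  faces of dimension greater than $k$ therefore contribute at most
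  $A(m+1)^{k+1}t^{k+1}$ to (\ref{cover}).

  Now let $H=F\times C$ be of dimension $j\leq k$. The space $\R^D$ is
  the orthogonal sum of the direction of $H$, of the span of $N_F$, and
  of the $m-\dim C$ coordinate axes of $\R^m$ which are orthogonal to
  $C$. In this decomposition, $N_H$ is the product of the origin, of
  $N_F$, and of $m-\dim C$ half-lines. So $N_H+tB^D$ is contained in the
  product of the $t$-neighbourhoods of these factors. The neighbourhood
  of a half-line has measure at most $1/2+t$. The neighbourhood of $N_F$
  in its span is covered by $N_F$ and by the $t$-neighbourhoods of the
  hyperplanes spanned by its facets. So its measure is at most
  $\gamma(F)(1+At)$. Therefore
  \[
  \mu_D(N_H+tB^D)\leq\theta_m\,\mu_j(tB^j)\,\gamma(H),
  \qquad\hbox{where }\theta_m=(1+At)(1+2t)^m.
  \]
  For $j<k$, we use $\mu_j(tB^j)\leq 1$. Since $g$ is thin,
  Lemma~\ref{low} applied with the set of all faces of $P$ gives
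  $\sum_{j<k}w_j(g,y)\leq A(m+1)^k2^{-m}$.

  Inequality~(\ref{cover}) now implies
  \[
  \mu_k(\eps B^k)\leq
  \theta_m\,\mu_k(tB^k)\,w_k(g,y)+A\,\theta_m(m+1)^k2^{-m}
  +A(m+1)^{k+1}t^{k+1}.
  \]
  Divide by $\mu_k(\eps B^k)$, which is equivalent to a positive
  constant times $\eps^k$, and let $m\to\infty$. Both $\theta_m$ and
  $\mu_k(tB^k)/\mu_k(\eps B^k)$ tend to $1$. The second term tends to
  $0$ because $\eps^{-k}$ is a power of $m$. The third term becomes
  $O(m^{k+1}\eps)=O(1/m)$. None of these estimates depends on $g$. Hence
  the result.
\end{proof}

\subsection{The main inequality}

\begin{thm} \label{main} Let $P$ be a polytope and let
  $f:P\rightarrow\R^k$ be a continuous map. There exists $y\in\R^k$ such
  that
  \[\boxed{w_k(f,y)+k\sum_{j<k}2^{k-j}\,w_j(f,y)\geq 1}.\]
\end{thm}

\begin{proof} Let $S(y)$ be the left-hand side. It takes finitely many
  values, so it suffices to prove that its maximum is at least $1-\eta$
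  for every $\eta>0$. By Lemma~\ref{stable}, there exists $r>0$ such
  that, for every $y$, there is a point $y'$ with
  $W_j^r(y)\leq w_j(f,y')$ for all $j$. Choose $m$ as in
  Proposition~\ref{large}. Let $g:P\times I^m\rightarrow\R^k$ be the
  thin map given by Proposition~\ref{extend} for $m$ and $r$. For a
  suitable point $y$, one has
  \begin{align*}
    1-\eta&\leq w_k(g,y)&&\hbox{by Proposition~\ref{large}}\\
    &\leq W_k^r(y)+\sum_{j<k}a_{m,j}W_j^r(y)
    &&\hbox{by Proposition~\ref{extend}}\\
    &\leq S(y')&&\hbox{by (\ref{series}) and the choice of $r$.}\qedhere
  \end{align*}
\end{proof}

\subsection{Optimality of the constant}

\begin{prop} \label{sharp} For every $\eta>0$, there exist a polytope
  $P$ and a linear map $f:P\rightarrow\R^k$ such that, for all
  $y\in\R^k$, one has $w_k(f,y)\leq 1+\eta$ and $w_j(f,y)\leq\eta$ for
  all $j<k$.
\end{prop}

\begin{proof} Let $M$ be a regular $q$-gon. Its vertices have external
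  angle $1/q$ and its edges have external angle $1/2$. Let $\ell$ be a
  linear form which is injective on the vertices of $M$. A level line of
  $\ell$ meets at most two edges if it contains no vertex, and at most
  three edges otherwise. Define $h:M\times M\rightarrow\R$ by
  $h(x,x')=\ell(x)+\delta\,\ell(x')$. Here $\delta>0$ is so small that
  the intervals $\ell(v)+\delta\,\ell(M)$, for $v$ a vertex of $M$, are
  pairwise disjoint. Fix $y\in\R$.

  The map $h$ is injective on the vertices, so $w_0(h,y)\leq q^{-2}$.

  Each edge of $M\times M$ has external angle $1/(2q)$. For each vertex
  $v'$, at most two edges of the form $e\times v'$ belong to $\F(h,y)$,
  except for at most one $v'$ for which there may be three. At most
  three edges of the form $v\times e'$ belong to $\F(h,y)$, since $v$ is
  determined by $y$. So $w_1(h,y)\leq 1+2/q$.

  The interval $y-\delta\,\ell(M)$ contains the image by $\ell$ of at
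  most one vertex. So it meets the images of at most three edges. If
  $F\times F'\in\F(h,y)$, there are therefore at most five possibilities
  for $F$. The external angles of all the faces $F'$ of $M$ add up to
  $2+q/2$. So $w_i(h,y)=O(q)$ for all $i\geq 2$, uniformly in $y$.

  Let $P=(M\times M)^k$ and $f=h\times\dots\times h$. For
  $y=(y_1,\dots,y_k)$, one has
  \[
  w_j(f,y)=\sum_{i_1+\dots+i_k=j}w_{i_1}(h,y_1)\cdots w_{i_k}(h,y_k).
  \]
  The term of index $(1,\dots,1)$ is at most $(1+2/q)^k$. Any other
  index with sum at most $k$ has at least one entry equal to $0$. It
  also has at least as many entries equal to $0$ as entries greater than
  $1$. So the corresponding term is $O(1/q)$. It remains to take $q$
  large.
\end{proof}

\section{Topological overlap of simple polytopes}
\label{applications}

\subsection{A general lower bound}

\begin{cor} \label{simple} Let $P$ be a simple polytope of dimension
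  $d\geq k$. Suppose that, for $0\leq j\leq k$, every $j$-face of $P$
  has external angle at most $\alpha_j$. Then
  \[
  \ov_k(P)\geq\frac{1}{\alpha_k}
  \Big(1-k^2\sum_{j<k}2^{k-j}\binom{d}{j}\alpha_j\Big).
  \]
\end{cor}

\begin{proof} Let $f:P\rightarrow\R^k$ be a continuous map. By
  Lemma~\ref{stable} and Proposition~\ref{thin}, there is a thin map $g$
  such that every set $\F(g,y)$ is contained in some set $\F(f,y')$. So
  it suffices to find a fibre of $g$ which meets the required number of
  $k$-faces.

  Since $P$ is simple, a face of dimension $i\leq j$ is contained in
  $\binom{d-i}{j-i}\leq\binom{d}{j}$ faces of dimension $j$. Since $g$
  is thin, one obtains $w_j(g,y)\leq k\binom{d}{j}\alpha_j$ for all
  $j<k$ and all $y$. Theorem~\ref{main} applied to $g$ then provides a
  point $y$ with
  \[w_k(g,y)\geq 1-k^2\sum_{j<k}2^{k-j}\binom{d}{j}\alpha_j.\]
  The number of $k$-faces in $\F(g,y)$ is at least $w_k(g,y)/\alpha_k$.
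\end{proof}

Note that $\ov_k(P)$ depends only on the combinatorial type of $P$. So
the external angles may be computed in any realization.

\subsection{The cube}

\begin{thm} \label{cube} For all $1\leq k\leq n$, one has
  \[
  \ov_k(I^n)\geq 2^{n-k}-k^2\sum_{j<k}\binom{n}{j}
  \qquad\hbox{and}\qquad
  \ov_k(I^n)\geq\frac{2^{n-k}}{k^3+1}.
  \]
\end{thm}

\begin{proof} The first inequality is Corollary~\ref{simple} with
  $\alpha_j=2^{j-n}$. For the second one, the image of a vertex lies in
  the images of $\binom{n}{k}$ faces of dimension $k$. So
  $\ov_k(I^n)\geq\binom{n}{k}$. If $2k\geq n$, then
  $\binom{n}{k}=\binom{n}{n-k}\geq 2^{n-k}$, and the proof is complete.
  If $2k<n$, then
  $\sum_{j<k}\binom{n}{j}\leq k\binom{n}{k}\leq k\ov_k(I^n)$. The first
  inequality then gives $(k^3+1)\ov_k(I^n)\geq 2^{n-k}$.
\end{proof}

The upper bound is obtained from products of the binary numbering of the
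vertices, which is optimal for $k=1$ \cite{Har}.

\begin{prop} \label{upper} For fixed $k$, one has
  $\ov_k(I^n)\leq\big((2/3)^k+o(1)\big)2^n$ as $n\to\infty$.
\end{prop}

\begin{proof} Let $b_n:I^n\rightarrow\R$ be the map
  $b_n(x)=\sum_{i=1}^n2^{i-1}x_i$. It is injective on the vertices. The
  images of the edges of direction $i$ are the intervals
  $[a,a+2^{i-1}]$, where $0\leq a<2^n$ is an integer whose residue
  modulo $2^i$ is less than $2^{i-1}$. A point $y$ lies in at most
  $\dist(y,2^i\Z)+1$ of them. One has
  \[\dist(y,2^i\Z)+\dist(y,2^{i-1}\Z)\leq 2^{i-1}\]
  for all $i\geq 1$. Grouping the directions two by two, starting from
  $i=n$, shows that $y$ lies in the images of at most
  $n+2^{n-1}+2^{n-3}+\dots\leq n+\frac23\,2^n$ edges.

  Write $n=n_1+\dots+n_k$ with $n_i\geq\lfloor n/k\rfloor$, and let
  $f=b_{n_1}\times\dots\times b_{n_k}$. Let $y\in\R^k$, and let
  $C_1\times\dots\times C_k\in\F(f,y)$ be a face of dimension $k$. The
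  number of those for which every $C_i$ is an edge is at most
  $\prod_i(n_i+\frac23\,2^{n_i})$. In the other case, some $C_i$ is a
  vertex, and this vertex is determined by $y$. There are at most
  $k\binom{n}{k}2^{n-\lfloor n/k\rfloor}=o(2^n)$ faces of this kind.
\end{proof}

\subsection{The permutohedron}

The permutohedron $\Pi_n$ is the convex hull of the points obtained by
permuting the coordinates of $(1,\dots,n)$. It is a simple polytope of
dimension $n-1$ in a hyperplane of $\R^n$.

\begin{thm} \label{perm} For fixed $k$, one has
  $\ov_k(\Pi_n)\geq(2^{-k/2}-o(1))\,(n-k)!$ as $n\to\infty$.
\end{thm}

\begin{proof} A face $F$ of dimension $j$ corresponds to an ordered
  partition $(S_1,\dots,S_r)$ of $\{1,\dots,n\}$ with $r=n-j$. Up to the
  line spanned by $(1,\dots,1)$, its normal cone consists of the vectors
  taking a constant value $u_i$ on each $S_i$, with
  $u_1\leq\dots\leq u_r$. So $\gamma(F)$ is the probability that
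  $u_1\leq\dots\leq u_r$, where the $u_i$ are independent centred
  Gaussian variables of variances $1/|S_i|$. The density of $u_i$ is at
  most $|S_i|^{1/2}$ times the standard Gaussian density, and
  $|S_i|\leq 2^{|S_i|-1}$. For $r$ independent standard Gaussian
  variables, the probability of a given order is $1/r!$. Therefore
  $\gamma(F)\leq 2^{j/2}/(n-j)!$. Apply Corollary~\ref{simple} with
  $\alpha_j=2^{j/2}/(n-j)!$. The sum over $j<k$ tends to $0$, hence the
  result.
\end{proof}

\end{document}
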